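# Null Fields in Unitary Representations and the Discrete Series of W-Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a vertex operator algebra of CFT type with central charge $c$ and maximal ideal $N$. We prove that $N$ acts by zero on every unitary $V$-module with finite-dimensional weight spaces. The condition on the weight spaces can be dropped if $N$ has no vectors of weight at most $c/24$. We use this to extend the Friedan–Qiu–Shenker theorem to the principal W-algebras of types A, D and E: if $c$ is smaller than the rank, then every unitary representation comes from the coset construction.

## 1 Introduction

A vertex operator algebra $V$ of CFT type has a unique maximal ideal $N$. Its elements are the *null fields*, whose vacuum correlation functions all vanish. Virasoro, affine and W-algebras have $N\neq0$ at many of the most interesting parameter values, and null fields act non-trivially on most of their modules. We ask whether they can do so on a unitary one.

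The question is motivated by the following classical result.

**Theorem 1.1** ([FQS, La, GKO]). *The Virasoro algebra has a non-zero unitary highest weight representation with $c<1$ if and only if $c=1-\frac{6}{m(m+1)}$ for an integer $m\ge2$. All such representations arise from the coset construction.*

These representations are precisely the irreducible modules of the simple quotient, so null fields vanish on them. For affine algebras the same conclusion follows from integrability. For minimal W-algebras it was conjectured by Kac, Möseneder Frajria and Papi [KMP1], and proved for highest weight modules in [AKMP]. Each of these arguments uses explicit information on the unitary weights. The closest general result known to us is the recent theorem of [KMP2], by which the existence of a unitary module forces $V/N$ to be unitary. That statement does not say how $N$ acts.

Now let $\mathfrak g$ be simple and simply laced, of rank $r$. The coset construction gives a discrete series of unitary representations of the principal W-algebra of $\mathfrak g$ with $c<r$ [BBSS, BS, ACL], and the simple W-algebra is unitary for all $c\ge r$ [KMP2]. The analogue of Theorem 1.1 asks whether the discrete series exhausts the range $c<r$. Non-unitarity results in type A, based on determinant formulae, go back to Mizoguchi [Mi], and we claim no priority for what is contained there. We know of no proof covering all simply laced types. At rational levels, non-unitarity of the simple algebra outside the discrete series can also be deduced from [OAI], which we do not use.

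Our argument has a parallel in an idea of Niestijl [Ni, Lemma 4.3, Prop. 4.4]. If the energy $\xi$ is bounded below and $[[\xi,\eta],\eta]$ is central, then this double commutator is non-negative, and its vanishing forces $[\xi,\eta]$ to act by zero. In this way the null space of a quadratic form produces an ideal in the kernel of the representation. The analogue here has $\xi=L_0$ and $\eta=\phi_m+\phi_{-m}$ for a null field $\phi$. The double commutator is now a mode of another null field, so it is not central. It is still non-negative on vectors of energy less than $m$, and we show that this conflicts with Virasoro covariance.

#### Structure of the paper

Part I deals with arbitrary vertex operator algebras. Section 3 treats null fields of large weight by a short algebraic argument. Section 4 makes that argument quantitative, and Section 5 uses the resulting bounds to treat all null fields. Part II deals with W-algebras and depends only on Sections 2 and 3. We find a negative vector in the vacuum module in Section 7 and complete the classification in Section 8.

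#### Overview of main results

Unitary representations are defined in Definition 2.1. The first two results concern a vertex operator algebra $V$ of CFT type, with no assumption of rationality or finite generation.

**Theorem 5.4.** *Every unitary representation of $V$ with finite-dimensional weight spaces factors through $V/N$.*

**Theorem 3.2.** *If $N_k=0$ for all $k\le c/24$, then every unitary representation of $V$ factors through $V/N$. In particular, this holds whenever $c<24$.*

For the third result, let $h$ be the Coxeter number of $\mathfrak g$ and put
$$c_\ell:=r\Big(1-\frac{h(h+1)}{(\ell+h)(\ell+h+1)}\Big).$$

**Theorem 8.4.** *Let $\mathfrak g$ be simple and simply laced, and suppose that the universal principal W-algebra $\mathcal W^k(\mathfrak g)$ has central charge $c<r$. It has a non-zero unitary representation if and only if $c=c_\ell$ for an integer $\ell\ge0$. In that case, a module admits a unitary structure if and only if it is a direct sum of the coset modules $M_{\lambda,\mu}$ of Section 6.*

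**Remark 1.2.** No real form is fixed in advance in Theorem 8.4. We do not classify unitary representations with $c\ge r$, or those of non-simply laced W-algebras.

# Part I. Null Fields

## 2 Unitary Representations

Let $V=\bigoplus_{n\ge0}V_n$ be a vertex operator algebra with $V_0=\mathbb C\Omega$, $\dim V_n<\infty$ and conformal vector $\omega$. Proper ideals are graded and meet $V_0$ trivially, so their sum $N$ is the unique maximal ideal.

For $a\in V_d$, put $a_n:=a_{(n+d-1)}$, and extend this notation linearly. Then $a_n$ lowers weights by $n$, and
$$[a_m,b_n]=\sum_{j\ge0}\binom{m+d-1}{j}(a_{(j)}b)_{m+n}.\tag{1}$$
If $\phi\in V_d$ is primary, then
$$[L_p,\phi_n]=((d-1)p-n)\phi_{p+n}.\tag{2}$$

**Definition 2.1.** A *unitary representation* of $V$ is a module $M=\bigoplus_{s\ge0}M_s$, graded by the eigenvalues of $L_0$, with an inner product such that
$$(a_n)^\dagger=(a^*)_{-n},\qquad a^*:=e^{L_1}(-1)^{L_0}\theta a,$$
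for some antilinear involutive automorphism $\theta$ of $V/\mathrm{Ann}(M)$ fixing $\omega$.

This includes the usual notion, in which $\theta$ is given on $V$ itself. Inner products are linear in the second variable.

In Part I we may replace $V$ by $V/\mathrm{Ann}(M)$, so that $\theta$ is defined on $V$ and preserves $N$. A primary vector $\phi$ is *Hermitian* if $\phi^*=\phi$. The primary vectors in $N_d$ are spanned by Hermitian ones. If $N\ne0$, then its lowest weight space contains a non-zero Hermitian primary.

Let $P_E$ be the projection onto weights $\le E$. If $b$ and $b'$ are linear combinations of modes that raise weights by more than $E$, then their adjoints vanish on $P_EM$. Hence
$$\langle b'\eta,b\xi\rangle=\langle\eta,[b'^\dagger,b]\xi\rangle,\qquad \xi,\eta\in P_EM.\tag{3}$$
In particular $[b^\dagger,b]\ge0$ on $P_EM$. This resembles the inequality of [Ni].

## 3 Null Fields of Large Weight

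We first show that a primary field of large weight cannot be positive at a point. The threshold recalls the twist gap bound $(c-1)/24$ of the conformal bootstrap [CLWY].

**Lemma 3.1.** *Let $O\in V_k$ be primary, and suppose that the form $\beta(\eta,\xi):=\sum_q\langle\eta,O_q\xi\rangle$ on $M$ is positive semidefinite. If $k>c/24$, then $O$ acts by zero.*

*Proof.* Let $\eta\in M_{s'}$, $\xi\in M_s$ and $p\in\mathbb Z$. Summing (2) over $n$ gives
$$\beta(L_{-p}\eta,\xi)=\beta(\eta,L_p\xi)+(kp+s'-s)\beta(\eta,\xi).\tag{4}$$
Suppose that $O$ acts non-trivially. Then $\beta\neq0$, so by the Cauchy–Schwarz inequality there is a homogeneous $\xi$ with $\beta(\xi,\xi)=1$. Choose it so that its weight $s$ is minimal in its class modulo $\mathbb Z$.

For $p>0$, the vector $L_p\xi$ lies in the radical of $\beta$. By (4), $\beta(L_{-p}\xi,\xi)=kp$ and $\beta(\xi,L_{-p'}L_p\xi)=0$ for $p,p'>0$. For $0<p\le p'$ we therefore have
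$$\beta(L_{-p}\xi,L_{-p'}\xi)=\beta(\xi,[L_p,L_{-p'}]\xi)+(kp-p')kp'.$$
The vectors $\zeta_p:=L_{-p}\xi-kp\,\xi$ thus satisfy
$$\beta(\zeta_p,\zeta_{p'})=\delta_{pp'}\Big(2sp+\frac c{12}(p^3-p)\Big)-k\min(p,p')^2 .$$
Take $\zeta=\sum_{p=1}^Rp^{-2}\zeta_p$. As $R\to\infty$, we get $\beta(\zeta,\zeta)=(c/12-2k)\log R+O(1)$. This is negative for large $R$, a contradiction. ∎

**Theorem 3.2.** *If $N_k=0$ for all $k\le c/24$, then every unitary representation $M$ of $V$ factors through $V/N$.*

*Proof.* We may assume that $M$ is faithful, and must show that $N=0$. Otherwise, let $\phi\in N_d$ be a non-zero Hermitian primary.

Suppose first that $\phi_{(j)}\phi=0$ for all $j\ge0$. Let $\xi\in M$ and $q\in\mathbb Z$. By (1) and (3), $\phi_{-m}\xi=0$ for large $m$. Hence, for large $m$,
$$((d-1)(m+q)+m)\phi_q\xi=[L_{m+q},\phi_{-m}]\xi=0.$$
So $\phi$ acts by zero, a contradiction.

There is therefore a largest $J\ge0$ with $O:=\phi_{(J)}\phi\ne0$. The vector $O$ lies in $N$. It is primary, because $L_pO$ is a multiple of $\phi_{(J+p)}\phi$ for $p>0$. Fix $\xi$ and $R$, and put $b=\sum_{n=m+1}^{m+R}\phi_{-n}$. By (1) and (3), as $m\to\infty$,
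$$0\le\|b\xi\|^2=\frac{m^J}{J!}\sum_{|q|<R}(R-|q|)\langle\xi,O_q\xi\rangle+O(m^{J-1}).$$
So the sum on the right is non-negative. Dividing by $R$ and letting $R\to\infty$ gives $\sum_q\langle\xi,O_q\xi\rangle\ge0$. By Lemma 3.1, $O$ acts by zero, a contradiction. ∎

## 4 Energy Bounds for Null Fields

In this section and the next, $c>1$ and $M$ is a unitary representation with finite-dimensional weight spaces. Its weights lie in $s_0+\mathbb N_0$, with $M_{s_0}\neq0$.

For $c>1$, Virasoro Verma modules of positive lowest weight are irreducible [KR]. They are therefore isomorphic to their duals, and have no extensions with each other on which $L_0$ is diagonalizable. It follows that $N$ is spanned by monomials in $L_{-1}$ and $L_{-2}$ applied to its primary vectors.

### 4.1 Norms of fields

A *field* is a sequence $A=(A_q)$ of operators such that $A_q$ lowers weights by $q$. We regard $A(x):=\sum_qA_qe^{-iqx}$ as a sesquilinear form on $M$. For an integer $E\ge1$, put
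$$\|A\|_E:=\|P_EA(x)P_E\|<\infty .$$
This is independent of $x$. Implied constants below do not depend on $E$, or on the frequency parameters $m$ and $R$.

Call $w$ a *multiplier of size $a$ and scale $m$* if $|w(q)|\le a$ and $|w(q+1)-w(q)|\le a/m$ on $[-m,m]\cap\mathbb Z$.

**Lemma 4.1.** *Let $w$ be such a multiplier, and let $F(x)=\sum F_qe^{-iqx}$ be a trigonometric polynomial with values in a normed space. If $\deg F\le m$ or $w(\pm m)=0$, then $\|\sum_{|q|\le m}w(q)F_q\|\lesssim a\sup_x\|F(x)\|$.*

*Proof.* Let $\tilde w$ be the piecewise linear function with $\tilde w(q/m)=w(q)$ for $|q|\le m$ and $\tilde w(y)=0$ for $|y|\ge2$. Its $H^1$-norm is $O(a)$. Hence $\tilde w(y)=\int u(s)e^{-isy}ds$ with $\|u\|_{L^1}\lesssim a$. The sum in question equals $\int u(s)F(s/m)ds$. ∎

We apply this to polynomials in $q$, and to the functions
$$w_j(q):=\sum_{n,n'\in I,\ n-n'=q}(n+n')^j,$$
where $I\subseteq[m,4m]$ is an interval of integers. These have size $O(m^{j+1})$ at every scale $\le m$.

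We also need the following estimate, which goes back to Buchholz [Bu]; see also [CTW]. If $a$ lowers weights by at least $m\ge1$, then
$$\|aP_E\|^2\le (E/m)\,\|P_E[a,a^\dagger]P_E\|.\tag{5}$$
Indeed, for $s\le E$ we have
$$\|aP_s\|^2\le\|a^\dagger P_{s-m}\|^2\le\|aP_{s-m}\|^2+\|P_E[a,a^\dagger]P_E\|,$$
and $aP_s=0$ for $s<m$.

**Lemma 4.2.** *The field $L^+(x):=\sum_{q\ge0}L_qe^{-iqx}$ satisfies $\|L^+\|_E\lesssim E^2$. Hence $\|\omega\|_E\lesssim E^2$.*

*Proof.* Put $\lambda=\|L^+\|_E$, so that $\|\omega\|_E\le2\lambda+E$. For $m\le E$, let $a=\sum_{m\le q<2m}L_q$. Then $[a,a^\dagger]=\sum_qw_1(q)L_q+O(m^4)$. Lemma 4.1 and (5) give $\|aP_E\|^2\lesssim Em(\lambda+E^2)$. Summing the norms over $m=1,2,4,\dots$ yields $\lambda\lesssim E+E(\lambda+E^2)^{1/2}$. ∎

**Lemma 4.3.** *For $v\in V_k$ we have $\|L_{-1}v\|_E\lesssim E\|v\|_E$ and $\|L_{-2}v\|_E\lesssim E^2\|v\|_E$.*

*Proof.* The first bound follows from $(L_{-1}v)_q=-(q+k)v_q$ and Lemma 4.1. The normal ordering formula gives
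$$(L_{-2}v)(0)=(L^+(0)-L_0)^\dagger v(0)+v(0)L^+(0)-(L_{-1}v)(0).$$
Since $L^+(0)$ preserves $P_EM$, the second bound follows from Lemma 4.2. ∎

### 4.2 The commutator of a primary field

Fix a Hermitian primary $\phi\in N_d$. By (1), there are unique fields $O^k$ with
$$[\phi_m,\phi_n]=\sum_{k=0}^{2d-1}(m-n)^{2d-1-k}\,O^k_{m+n}.$$
Taking adjoints shows that $(O^k_q)^\dagger=O^k_{-q}$. Formula (1) also shows that $O^k$ is a linear combination of fields $(q^iv_q)_q$ with $v\in N_l$ and $l+i\le k$. Put $y_k:=\|O^k\|_E$.

**Lemma 4.4.** *There are homogeneous polynomials $\pi_{kl}$ of degree $k-l+1$ such that*
$$[L_p,O^k_{q-p}]=(kp-q)O^k_q+\sum_{l<k}\pi_{kl}(p,q)O^l_q .$$

*Proof.* Put $u=m-n$, $q=m+n$ and $j=2d-1-l$. Expand $[L_p,[\phi_m,\phi_n]]$ using the Jacobi identity and (2). The coefficient of $O^l_{p+q}$ is
$$\Big((d-1)p-\frac{q+u}2\Big)(u+p)^j+\Big((d-1)p-\frac{q-u}2\Big)(u-p)^j .$$
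This is homogeneous of degree $j+1$. It has no $u^{j+1}$ term, and its $u^j$ coefficient is $(l-1)p-q$. Now compare powers of $u$ and replace $q$ by $q-p$. ∎

**Lemma 4.5.** *We have $\|\phi\|_E^2\lesssim\sum_kE^{2d-k}y_k$.*

*Proof.* Put $m=E+1$, $a=\sum_{p=m}^{4m}L_{-p}$ and $b=\sum_{n=2m}^{3m}\phi_{-n}$. For $\xi,\eta\in P_EM$, equations (2) and (3) give
$$\langle a\eta,b\xi\rangle=\sum_{|q|\le E}w(q)\langle\eta,\phi_q\xi\rangle,\qquad w(q)=(m+1)\big(\tfrac52dm+(d-1)q\big).$$
The function $1/w$ is a multiplier of size $O(E^{-2})$ and scale $E$. Hence $\|\phi\|_E\lesssim E^{-2}\|aP_E\|\,\|bP_E\|$. By (3) and Lemmas 4.1 and 4.2, we have $\|aP_E\|^2\lesssim E^4$ and $\|bP_E\|^2\lesssim\sum_kE^{2d-k}y_k$. ∎

The next lemma is the quantitative form of Lemma 3.1.

**Lemma 4.6.** *If $k>c$, then $y_k\lesssim\sum_{i<k}E^{k-i}y_i$.*

*Proof.* Take integers $R>E$ and $m>3R$, and a unit vector $\xi\in P_EM$. Put
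$$F_l(x):=\langle\xi,O^l(x)\xi\rangle,\qquad \varepsilon_l:=\frac ERy_l+\sum_{i<l}R^{l-i}y_i,\qquad \zeta:=R^{-2}\sum_{R\le p<2R}(L_{-p}\xi-kp\,\xi).$$

*Step 1: expectation values in $\zeta$.* For $|p|,|p'|\le2R$, Lemmas 4.4 and 4.1 give
$$\langle\xi,[L_p,O^l(x)]\xi\rangle=e^{ipx}\,lp\,F_l(x)+O(R\varepsilon_l),\tag{6}$$
$$\langle\xi,[[L_p,O^l(x)],L_{-p'}]\xi\rangle=e^{i(p-p')x}\,lp'(lp-p')F_l(x)+O(R^2\varepsilon_l).\tag{7}$$
Now let $R\le p,p'<2R$, and write $O=O^l(x)$. Since $L_p\xi=L_{p'}\xi=0$, we have
$$\langle L_{-p}\xi,OL_{-p'}\xi\rangle=\langle\xi,[[L_p,O],L_{-p'}]\xi\rangle+(p+p')\langle\xi,OL_{p-p'}\xi\rangle+\delta_{pp'}\tfrac c{12}(p^3-p)F_l(x).$$
When $p<p'$, substitute
$$\langle\xi,OL_{p-p'}\xi\rangle=\langle L_{p'-p}\xi,O\xi\rangle-\langle\xi,[L_{p-p'},O]\xi\rangle.$$
Sum over $p$ and $p'$. The terms containing $L_s\xi$ with $s\ge0$ carry the multiplier $w_1(s)$. By Lemmas 4.1 and 4.2, they contribute $O(R^2E^2y_l)$. Evaluating the other terms by (6) and (7), we find that the sum equals
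$$F_l(x)\sum_{p,p'}\Big(e^{i(p-p')x}\big(l^2pp'-l\min(p,p')^2\big)+\delta_{pp'}\tfrac c{12}(p^3-p)\Big)+O(R^4\varepsilon_l).$$
The terms $\langle L_{-p}\xi,O\xi\rangle$ and their conjugates are given by (6). Altogether,
$$\sup_x|\langle\zeta,O^l(x)\zeta\rangle|\lesssim\sum_{i\le l}R^{l-i}y_i,\qquad \langle\zeta,O^k(0)\zeta\rangle=-\gamma F_k(0)+O(\varepsilon_k),\tag{8}$$
where
$$\gamma=R^{-4}\Big(k\sum_{p,p'}\min(p,p')^2-\frac c{12}\sum_p(p^3-p)\Big)\ge k-\frac{2c}3\ge\frac13 .$$

*Step 2: positivity.* Let $\psi$ be $\xi$ or $\zeta$. Then $\psi\in P_{3R}M$, and $\psi$ satisfies the first bound in (8). For $b=\sum_{m\le n<2m}\phi_{-n}$, equation (3) gives
$$0\le\|b\psi\|^2=\sum_l\sum_qw_{2d-1-l}(q)\langle\psi,O^l_q\psi\rangle .$$
Here $w_{2d-1-k}(0)\ge m^{2d-k}$. The function $w_{2d-1-k}-w_{2d-1-k}(0)$ is a multiplier of size $O(m^{2d-k}R/m)$ and scale $3R$. By Lemma 4.1 and (8),
$$-\langle\psi,O^k(0)\psi\rangle\lesssim\frac Rmy_k+\sum_{i\ne k}m^{k-i}y_i .$$
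The choice $\psi=\xi$ bounds $F_k(0)$ from below, and the choice $\psi=\zeta$ bounds it from above. As $O^k(0)$ is Hermitian, taking the supremum over $\xi$ gives
$$y_k\lesssim\Big(\frac ER+\frac Rm\Big)y_k+\sum_{i\ne k}m^{k-i}y_i .$$

*Step 3: absorption.* Put $x_i=E^{-i}y_i$. Take $R=KE$ with a large fixed integer $K$, and $m=sE$ with $s\ge K^2$. The first term on the right is then absorbed. So there is a constant $C$ such that
$$x_k\le C\sum_{i\ne k}s^{k-i}x_i\qquad\text{for all }k>c\text{ and all integers }s\ge K^2.$$
We argue by downward induction on $k$. If the lemma holds for all larger indices, then $\sum_{i>k}x_i\le C'\sum_{i\le k}x_i$. Choosing $s\ge\max(K^2,2CC')$ gives $x_k\lesssim\sum_{i<k}x_i$. ∎

**Proposition 4.7.** *Every Hermitian primary $\phi\in N_d$ satisfies $\|\phi\|_E\lesssim E^d$.*

*Proof.* Choose a basis of Hermitian primaries for the primary vectors of $N$ of weight at most $c$. It is finite. Let $B(E)$ be the maximum of $E^{-\mathrm{wt}\,\chi}\|\chi\|_E$ over its elements $\chi$, or $0$ if it is empty.

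Lemmas 4.3 and 4.1 give $y_k\lesssim E^kB(E)$ for $k\le c$. Lemma 4.6 extends this bound to all $k$. By Lemma 4.5,
$$E^{-d}\|\phi\|_E\lesssim B(E)^{1/2}$$
for each Hermitian primary $\phi\in N_d$. Applied to the basis elements, this gives $B(E)\lesssim B(E)^{1/2}$. Hence $B$ is bounded. ∎

## 5 Null Fields of Arbitrary Weight

Fix a Hermitian primary $\phi\in N_d$. Let $\mathcal H$ be the completion of $M$, and let $\mathcal H^\infty$ be the space of smooth vectors for $L_0$.

Proposition 4.7 implies polynomial energy bounds for $\phi$. For real $f\in C^\infty(S^1)$, we can therefore form the symmetric operators $\phi(f)=\sum\hat f_n\phi_n$ and $T(f)=\sum\hat f_nL_n$ on $\mathcal H^\infty$. We use the following standard facts; see [CTW, §2] and [CKLW, §§3 and 6].

- These operators preserve $\mathcal H^\infty$, and commute there when the test functions have disjoint supports.
- $T(f)$ is essentially self-adjoint, and is bounded below if $f\ge0$ [FH].
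- There is a projective unitary representation $U$ of $\mathrm{Diff}_+(S^1)$ that preserves $\mathcal H^\infty$, with $U(\exp f)=e^{iT(f)}$ and
$$U(\gamma)\phi(f)U(\gamma)^*=\phi\big((\gamma'^{\,d-1}f)\circ\gamma^{-1}\big),\qquad U(\gamma)T(f)U(\gamma)^*=T\big((\gamma'f)\circ\gamma^{-1}\big)+\text{const}.$$

The next two lemmas adapt the local energy bounds of Carpi, Tanimoto and Weiner [CTW] to the estimate of Proposition 4.7.

**Lemma 5.1.** *Let $f$ be supported in an interval $J$, and let $0\le g\le1$ be smooth with $g=1$ on $J$. For a suitable constant $t_0$, the operator $K=T(g)+t_0$ satisfies $K\ge1$ and $\|\phi(f)\xi\|\lesssim\|K^d\xi\|$ for $\xi\in\mathcal H^\infty$.*

*Proof.* Suppose that $T(g)\ge-t_1$, and put $t_0=t_1+2s_0+1$. For $0<\epsilon\le1$, choose $\lambda\in(0,1]$ and a diffeomorphism $\gamma$ with $\gamma'=\lambda(1+\epsilon)/(g+\epsilon)$. Then
$$U(\gamma)(T(g)+\epsilon L_0)U(\gamma)^*=\lambda(1+\epsilon)L_0+b.$$
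Comparing lower bounds gives $b\ge-t_1-2s_0$.

On $J$, the map $\gamma$ is affine with slope $\lambda$. So $U(\gamma)\phi(f)U(\gamma)^*=\phi(\tilde f)$, where $\|\tilde f^{(i)}\|_{L^1}=\lambda^{d-i}\|f^{(i)}\|_{L^1}$.

For $u\in\mathbb N_0$, let $Q_u$ be the spectral projection of $\lambda L_0$ for $[u,u+1)$. Since $[L_0,\phi(\tilde f)]=i\phi(\tilde f')$, Proposition 4.7 gives, for each $i$ and uniformly in $\epsilon$,
$$\|Q_u\,\mathrm{ad}(\lambda L_0)^i(\phi(\tilde f))\,Q_{u'}\|\lesssim(1+u+u')^d .$$
Any $X=Q_uXQ_{u'}$ satisfies $(|u-u'|-1)\|X\|\le\|[\lambda L_0,X]\|$. Using $i=0$ and $i=d+2$, we obtain
$$\|Q_u\phi(\tilde f)Q_{u'}\|\lesssim(1+u')^d(1+|u-u'|)^{-2}.$$
Schur's test gives $\|\phi(\tilde f)\xi\|\lesssim\|(1+\lambda L_0)^d\xi\|$. Conjugating back yields $\|\phi(f)\xi\|\lesssim\|(K+\epsilon L_0)^d\xi\|$, uniformly in $\epsilon$. Now let $\epsilon\to0$. ∎

Let $\mathcal N(J)$ be the von Neumann algebra generated by the closures of the operators $\phi(f)$ with $\operatorname{supp}f\subset J$.

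**Lemma 5.2.** *If $J_1$ and $J_2$ have disjoint closures, then $\mathcal N(J_1)$ and $\mathcal N(J_2)$ commute.*

*Proof.* Let $A_i$ be the closure of $\phi(f_i)$, where $\operatorname{supp}f_i\subset J_i$. Choose self-adjoint $K_i$ as in Lemma 5.1, using functions $g_i$ with disjoint supports.

By covariance, $e^{itK_1}$ commutes with $A_2$. It also commutes with $K_2$, since no non-zero shift of $K_2$ is unitarily equivalent to $K_2$. The same holds with the indices exchanged.

The space $\mathcal H^\infty$ is invariant under $e^{itK_i}$, so it is a core for $K_i^d$. Hence $\mathrm{Dom}\,K_i^d$ is contained in $\mathrm{Dom}\,A_i$ and is a core for $A_i$. Moreover, $x:=A_1K_1^{-d}$ is bounded.

As $x$ commutes with $e^{itK_2}$, both $x$ and $x^*$ map $\mathcal H^\infty$ into $\mathrm{Dom}\,K_2^d\subseteq\mathrm{Dom}\,A_2$. For $\xi,\eta\in\mathcal H^\infty$, we have
$$\langle A_2\eta,x\xi\rang=\langle A_2A_1\eta,K_1^{-d}\xi\rangle=\langle A_1\eta,K_1^{-d}A_2\xi\rangle=\langle\eta,xA_2\xi\rangle .$$
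Thus $x$ and $x^*$ both commute with $A_2$. Every unitary in $W^*(A_2)$ therefore commutes with $x$ and $K_1$, and hence with $A_1$. ∎

For $0<\delta\le1$, let $D_\delta$ be the dilation $\tan(x/2)\mapsto\delta\tan(x/2)$. Put $J=(-\pi/2,\pi/2)$, so that $D_\delta J$ has length at most $4\delta$. Write $y_\delta:=U(D_\delta)yU(D_\delta)^*$.

**Lemma 5.3.** *For each homogeneous $\xi\in M$ there is a constant $C_\xi$ such that*
$$|\langle\xi,y_\delta\xi\rangle-\langle\xi,y_{\delta'}\xi\rangle|\le C_\xi\sqrt\delta$$
*for all self-adjoint contractions $y\in\mathcal N(J)$ and all $0<\delta'\le\delta\le1$.*

*Proof.* The operator
$$a=\frac1{2\pi}\int_0^{2\pi} e^{ix}e^{ixL_0}y_\delta e^{-ixL_0}dx$$
is the component of $y_\delta$ that lowers weights by one. By Lemma 5.2, two rotated copies of $y_\delta$ commute when their angles are more than $4\delta$ apart. Hence $\|[a,a^*]\|\le4\delta$, and (5) gives $\|aP_E\|^2\le4E\delta$.

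The dilations are generated by a multiple of $L_1-L_{-1}$. So $\delta\frac d{d\delta}\langle\xi,y_\delta\xi\rangle$ is a fixed combination of matrix elements of $y_\delta$ between $\xi$ and $L_{\pm1}\xi$. These are matrix elements of $a$ or $a^*$, and are $O(\sqrt\delta)$. Integration gives the claim. ∎

**Theorem 5.4.** *Every unitary representation $M$ of $V$ with finite-dimensional weight spaces factors through $V/N$.*

*Proof.* We may assume that $M$ is faithful and, by Theorem 3.2, that $c>1$. It suffices to show that every Hermitian primary $\phi\in N_d$ acts by zero. We can check this on each class of weights modulo $\mathbb Z$ separately, so the preceding results apply.

Let $\xi\in M$ be homogeneous. Since $\phi_{(2d-1)}\phi\in N_0=0$, equations (1) and (3) give $\|\phi_{-n}\xi\|^2=O(n^{2d-2})$ as $n\to\infty$. If $f$ is supported in $J$, then $\phi(f)_\delta=\phi(f_\delta)$, where $|\hat f_\delta(n)|\lesssim\delta^d(1+\delta|n|)^{-d}$. Hence
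$$\|\phi(f)_\delta\,\xi\|^2=\sum_n|\hat f_\delta(n)|^2\|\phi_n\xi\|^2=O(\delta).\tag{9}$$

Choose a dense sequence $(f_i)$ of real test functions in $J$, and let $A_i$ be the closure of $\phi(f_i)$. Put
$$b=\sum_{i\ge1}2^{-i}A_i^*A_i(1+A_i^*A_i)^{-1}\in\mathcal N(J).$$
By (9), $\langle\xi,b_\delta\xi\rangle\to0$ as $\delta\to0$. For $\lambda>0$, the same is then true of $y=\lambda b(1+\lambda b)^{-1}\le\lambda b$. Lemma 5.3 gives $\langle\xi,y_\delta\xi\rangle\le C_\xi\sqrt\delta$, independently of $\lambda$. Letting $\lambda\to\infty$, we find that the support projection $z$ of $b$ satisfies
$$\langle\xi,z_\delta\xi\rangle\le C_\xi\sqrt\delta .\tag{10}$$

Now take $\eta\in\ker b_\delta$ and a homogeneous $\zeta\in M$. The distribution $f\mapsto\langle\eta,\phi(f)\zeta\rangle$ vanishes on $D_\delta J$. Its Fourier coefficients $\langle\eta,\phi_n\zeta\rangle$ vanish for large $n$, so the distribution is zero. Thus $\xi=\phi_n\zeta$ satisfies $z_\delta\xi=\xi$ for every $\delta$. By (10), $\phi_n\zeta=0$. ∎

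# Part II. The Discrete Series of W-Algebras

## 6 Notation

Let $\mathfrak g$ be simple and simply laced, of rank $r$ and Coxeter number $h$. We write $\mathfrak h$, $W$, $Q$, $\rho$ and $\vartheta$ for a Cartan subalgebra, the Weyl group, the root lattice, the Weyl vector and the highest root. Roots have square length $2$. Let $P_+$ be the set of dominant integral weights, and let $P_+^\ell$ consist of those with $(\mu,\vartheta)\le\ell$.

Let $E_\mu$ be the simple $\mathfrak g$-module of highest weight $\mu\in P_+$. Let $V^\kappa(\mu)$ be the corresponding Weyl module of level $\kappa$, and $\mathsf L_\kappa(\mu)$ its simple quotient. We grade them so that $E_\mu$ has degree
$$\Delta_\mu=\frac{(\mu,\mu+2\rho)}{2(\kappa+h)}.$$
Put $\Lambda:=\mathsf L_1(0)$, which is the lattice vertex algebra of $Q$.

Let $t=k+h\ne0$. We use the following known results on $\mathcal W^k(\mathfrak g)$.

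**(W1)** The central charge is $r\big(1-h(h+1)(t-1)^2/t\big)$, and the algebras with parameters $t$ and $1/t$ are isomorphic. This is Feigin–Frenkel duality; see [AFO] for arbitrary $t$.

**(W2)** If $\kappa\ge0$ and $t=(\kappa+h)/(\kappa+h+1)$, then $\mathcal W^k(\mathfrak g)$ is isomorphic to the coset $C^\kappa:=(V^\kappa(0)\otimes\Lambda)^{\mathfrak g[z]}$ [ACL, Main Thm. 2]. Its central charge is $c_\kappa$. We denote its maximal ideal by $N^\kappa$.

**(W3)** For $\ell\in\mathbb N_0$, the quotient $C^\ell/N^\ell$ is rational and equals $(\mathsf L_\ell(0)\otimes\Lambda)^{\mathfrak g[z]}$. Its simple modules are, with repetitions,
$$M_{\lambda,\mu}=\mathrm{Hom}_{\hat{\mathfrak g}}\big(\mathsf L_{\ell+1}(\lambda),\mathsf L_\ell(\mu)\otimes\mathsf L_1(\nu)\big).$$
Here $\lambda\in P_+^{\ell+1}$ and $\mu\in P_+^\ell$, and $\nu\in P^1_+$ is determined by $\lambda-\mu-\nu\in Q$. See [A1] and [ACL, Main Thms. 1 and 3].

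**(W4)** The algebra $V=\mathcal W^k(\mathfrak g)$ is freely generated by $r$ vectors whose weights are the degrees $2,\dots,h$ of $W$. The Miura map embeds $V$ in the Heisenberg vertex algebra of $\mathfrak h$ at level $t$. Discarding all terms that contain derivatives identifies $V/C_2(V)$ with $S(\mathfrak h)^W$ [A2]. Here $C_2(V)$ is the span of the vectors $a_{(-2)}b$.

The compact real form of $\mathfrak g$ defines an antilinear involution $\theta_0$ of $C^\kappa$. It also defines a contravariant Hermitian form $(\cdot|\cdot)_\kappa$ on $V^\kappa(0)\otimes\Lambda$. The restriction of this form to $C^\kappa$ is the invariant Hermitian form associated with $\theta_0$, and has radical $N^\kappa$. The modules $M_{\lambda,\mu}$ are unitary with respect to $\theta_0$.

## 7 The Vacuum Form of the Coset

Let $\kappa\ge0$. Consider graded $\hat{\mathfrak g}$-modules $Y$ of level $\kappa$ whose graded pieces are finite-dimensional and whose degrees are bounded below. Put $F(Y):=(Y\otimes\Lambda)^{\mathfrak g[z]}$, graded by total degree.

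**Lemma 7.1.** *The functor $F$ is exact. For every contravariant Hermitian form on $Y$, the space $F(Y)$ is an orthogonal direct summand of $Y\otimes\Lambda$. For $\mu\in P_+\cap Q$,*
$$\dim F(V^\kappa(\mu))_m=\dim(E_\mu\otimes\Lambda_{m-\Delta_\mu})^{\mathfrak g}.$$
*This dimension is $0$ for $m<\Delta_\mu+|\mu|^2/2$, and is $1$ for $m=\Delta_\mu+|\mu|^2/2$.*

*Proof.* Let $S$ be the Sugawara energy operator of the diagonal action on $Y\otimes\Lambda$, which has level $\kappa+1$. On vectors killed by the positive modes, $S$ is a positive multiple of the Casimir operator of $\mathfrak g$. Positive modes lower the eigenvalues of $S$. It follows that $S$ has non-negative spectrum, and that its generalized kernel is $F(Y)$. This gives exactness, and also orthogonality, because $S$ is symmetric.

The module $V^\kappa(\mu)\otimes\Lambda$ is filtered by the Weyl modules of level $\kappa+1$ induced from $E_\mu\otimes\Lambda_i$. This gives the dimension formula. Finally, a weight $\gamma\in Q$ first occurs in $\Lambda$ in degree $|\gamma|^2/2$, with multiplicity one. If $\gamma$ is dominant, the corresponding vector is a highest weight vector for $\mathfrak g$. ∎

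**Lemma 7.2.** *Let $\kappa+h=p/q$ in lowest terms, and put $j=p-h+1$. If $0\ne\mu\in P_+$ and $\mu+\rho\in W\rho+pQ$, then $\Delta_\mu\ge qj$ and $|\mu|^2/2\ge j^2$.*

*Proof.* Write $\mu+\rho=w\rho+p\gamma$. Then $\gamma\ne0$. Express $\gamma$ as a sum of as few roots as possible. These roots have non-negative mutual inner products, so there are at most $|\gamma|^2/2$ of them. Hence $|(w'\rho,\gamma)|\le(h-1)|\gamma|^2/2$ for all $w'\in W$. Therefore
$$(\mu,\gamma)\ge j|\gamma|^2,\qquad \Delta_\mu=\frac q2\big(p|\gamma|^2+2(w\rho,\gamma)\big)\ge\frac{qj}2|\gamma|^2 .$$
The claim follows from $|\gamma|^2\ge2$ and the Cauchy–Schwarz inequality. ∎

**Proposition 7.3.**

1. *If $\kappa$ is irrational, then $N^\kappa=0$. Otherwise, in the notation of Lemma 7.2, $N^\kappa_m=0$ for $m<j(j+q)$.*
2. *Let $\ell\ge1$ be an integer, let $n=(\ell+1)(\ell+2)$, and let $\ell-1<\kappa<\ell$. Then $N^\kappa_m=0$ for $m\le\max(n,2h)$. The form $(\cdot|\cdot)_\kappa$ is positive definite on $C^\kappa_m$ for $m<n$, and has exactly one negative direction on $C^\kappa_n$.*

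*Proof.* (1) By Lemma 7.1, $N^\kappa=F(R^\kappa)$, where $R^\kappa$ is the maximal submodule of $V^\kappa(0)$. The composition factors $\mathsf L_\kappa(\mu)$ of $R^\kappa$ have $\Delta_\mu$ a positive integer. So there are none if $\kappa$ is irrational. If $\kappa$ is rational, then $\mu+\rho\in W\rho+pQ$ by the linkage principle [KK]. Now apply Lemmas 7.1 and 7.2.

(2) Consider rational $\kappa>\ell-1$. If $q\ge2$, then $j>\ell+h$, so $j(j+q)>\max(n,2h)$. If $\kappa$ is an integer, then $j(j+q)=(\kappa+1)(\kappa+2)$. Thus, for $\kappa>\ell-1$ and $m\le n$, the form on $C_m^\kappa$ is non-degenerate except possibly when $(\kappa,m)=(\ell,n)$.

Identify the spaces $V^\kappa(0)$ using a PBW basis. Then $C^\kappa_m$ is a spectral subspace of $S$ of constant dimension, so it depends analytically on $\kappa$. The form is positive semidefinite at $\kappa=\ell+1$. By continuity, it is positive definite on $C_m^\kappa$ for $m<n$ and $\kappa>\ell-1$, and on $C^\kappa_n$ for $\kappa>\ell$.

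To cross $\kappa=\ell$, we use Jantzen's derivative form. Put $j=\ell+1$. The module $R^\ell$ is generated by the singular vector $v=e_\vartheta(-1)^j\Omega$ [K], and
$$(v|v)_\kappa=j!\,\kappa(\kappa-1)\cdots(\kappa-\ell).$$
The derivative of the form at $\kappa=\ell$ restricts to a contravariant form $b'$ on $R^\ell$, with $b'(v,v)\ne0$. So $b'$ is the pull-back of a non-degenerate form on $\mathsf L_\ell(j\vartheta)$.

Consider the surjections
$$V^\ell(j\vartheta)\to R^\ell\to\mathsf L_\ell(j\vartheta).$$
We have $j\vartheta+\rho\in W\rho+pQ$. The composition factors $\mathsf L_\ell(\mu)$ of the kernels therefore satisfy the hypothesis of Lemma 7.2, and they have $\Delta_\mu>j$. So $F$ turns both surjections into isomorphisms in degree $n=j+j^2$. By Lemma 7.1, $N_n^\ell$ is a line on which the derivative of the form is non-zero.

Hence the Gram determinant of $C^\kappa_n$ has a simple zero at $\kappa=\ell$. Exactly one eigenvalue changes sign there, and no further change occurs in $(\ell-1,\ell)$. ∎

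## 8 Unitary Representations with $c<r$

Let $U=C^\kappa/N^\kappa$. Since $U_1=0$, it carries a unique invariant bilinear form $B$ with $B(\Omega,\Omega)=1$, and this form is symmetric and non-degenerate [Li]. The following lemma is a case of the theorem of [KMP2]. We include its short proof.

**Lemma 8.1.** *If $U$ has a non-zero representation that is unitary with respect to $\theta$, then $(a|b):=B(\theta a,b)$ is positive definite.*

*Proof.* For quasi-primary $a\in U_d$, we have $(a^*)_{(2d-1)}a=(a|a)\Omega$. By (1) and (3), as $m\to\infty$,
$$\|a_{-m}\xi\|^2=\frac{m^{2d-1}}{(2d-1)!}(a|a)\|\xi\|^2+O(m^{2d-2}).$$
So $(a|a)\ge0$. The $\mathfrak{sl}_2$-decomposition of $U$ shows that the form is semidefinite, and it is non-degenerate. ∎

To handle involutions other than $\theta_0$, we need to control automorphisms.

**Lemma 8.2.** *Suppose that $N^\kappa_m=0$ for $m\le2h$, and let $s\ne1$ be an involutive automorphism of $U$ fixing $\omega$. In degrees $\le2h$, the map $s$ acts on $U/C_2(U)$ as a non-trivial diagram automorphism acts on $S(\mathfrak h)^W$. The least $m$ with $s|_{U_m}\ne1$ is $3$ in type $A_r$, $r$ in type $D_r$, and $5$ in type $E_6$.*

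*Proof.* Write $\bar a\in S(\mathfrak h)^W$ for the image of $a\in C^\kappa$ under (W4). By Wick's theorem,
$$\overline{a_{(-1)}b}=\bar a\bar b,\qquad \overline{a_{(1)}b}=t\,(d\bar a,d\bar b).$$
Let $u_1,\dots,u_r$ be basic invariants. They have degree at most $h$. So $s$ induces a graded automorphism $\bar s$ of $S(\mathfrak h)^W$ that preserves the pairing $(du,dv)$.

The discriminant $\prod_{\alpha>0}\alpha^2$ is proportional to $\det(du_i,du_j)$, so $\bar s$ preserves it up to a scalar. Near a regular point, $\bar s$ therefore lifts to a holomorphic map $A$ with $\bar s(u)=u\circ A$. This map is an isometry of a flat metric, and hence is affine. It is linear because $\bar s$ fixes the quadratic invariant $\bar\omega$. It permutes the root hyperplanes and is orthogonal, so it permutes the roots. Thus $\bar s$ is induced by a diagram automorphism.

Let $m$ be least with $s|_{U_m}\ne1$. Then $m\le h$ by (W4), and $s$ fixes $C_2(U)_m$ pointwise. Being an involution, $s$ must act non-trivially on $U_m/C_2(U)_m$. So $m$ is the least degree in which the diagram automorphism moves an invariant. These degrees are the ones listed. ∎

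**Proposition 8.3.** *If $\kappa\ge0$ is not an integer, then $U$ has no non-zero unitary representation.*

*Proof.* Let $\ell$ and $n\ge6$ be as in Proposition 7.3(2). Suppose that such a representation exists, with involution $\theta$.

By Lemma 8.1, the form $(\cdot|\cdot)$ is positive definite. The automorphism $g=\theta\theta_0$ satisfies $(a|b)_\kappa=(ga|b)$. So $g$ is self-adjoint on each $U_m$, and its eigenspaces define a grading of $U$ by $\mathbb R^\times$. Hence $s=\mathrm{sign}(g)$ is an involutive automorphism. The form $(\cdot|\cdot)_\kappa$ is positive definite on its $+1$ eigenspace and negative definite on its $-1$ eigenspace.

By Proposition 7.3, $s$ is the identity in degrees below $n$, but not in degree $n$. By Lemma 8.2, this is only possible if $\mathfrak g=\mathfrak{so}(2n)$.

In that case, let $\sigma$ be the automorphism of $V^\kappa(0)\otimes\Lambda$ induced by a reflection in $O(2n)$ that fixes the root vectors $e_{\pm\vartheta}$. It preserves $C^\kappa$ and the form. The dimension formula of Lemma 7.1 holds $\sigma$-equivariantly. Realize $\Lambda$ as the even part of $2n$ free fermions. Their product is a $\sigma$-odd element of $\Lambda_n^{\mathfrak g}$, so $\sigma\ne1$ on $U_n$.

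By Lemma 8.2, $s\sigma$ is the identity on $Z:=C_2(U)_n$ and on $U_n/Z$. The subspace $Z$ is $\theta$-stable, so $B$ is non-degenerate on it. Since $s\sigma$ preserves $B$, it is also the identity on $Z^\perp$. Thus $s=\sigma$ on $U_n$, and the $\sigma$-odd part of $C^\kappa_n$ is negative definite.

On the other hand, the line $N^\ell_n$ is $\sigma$-even. Indeed, with $j=\ell+1$, the proof of Proposition 7.3 identifies it with $(E\otimes E')^{\mathfrak g}$. Here $E$ and $E'$ are the $\mathfrak g$-modules generated by $v$ and by
$$v'=e_\vartheta(-2j+1)\cdots e_\vartheta(-3)e_\vartheta(-1)\Omega\in\Lambda_{j^2}.$$
A non-zero invariant has a non-zero component along $v\otimes e_{-\vartheta}^{2j}v'$, and $\sigma$ fixes this vector.

Consequently, the form on the odd part in degree $n$ is non-degenerate at every level greater than $\ell-1$. It is positive at level $\ell+1$, and hence also at level $\kappa$. This is a contradiction. ∎

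**Theorem 8.4.** *Suppose that $\mathcal W^k(\mathfrak g)$ has central charge $c<r$. It has a non-zero unitary representation if and only if $c=c_\ell$ for an integer $\ell\ge0$. In that case, a module admits a unitary structure if and only if it is a direct sum of the modules $M_{\lambda,\mu}$.*

*Proof.* Let $M\ne0$ be unitary. Evaluating $\|L_{-m}\xi\|^2$ for large $m$ shows that $c\ge0$. By (W1), $t$ is real and positive, and we may assume that $t<1$. Then $t=(\kappa+h)/(\kappa+h+1)$ with $\kappa\ge0$, so (W2) applies.

Since $r<h$,
$$c=\frac{r\kappa(\kappa+2h+1)}{(\kappa+h)(\kappa+h+1)}\le2\kappa .$$
For rational $\kappa$ we have $j\ge\kappa+1$. So by Proposition 7.3(1), $N^\kappa$ has no non-zero vectors of weight less than $(\kappa+1)(\kappa+2)$. This number exceeds $c/24$.

By Theorem 3.2, $M$ is a representation of $C^\kappa/N^\kappa$. By Proposition 8.3, $\kappa$ is an integer $\ell$. By (W3), $M$ is a direct sum of modules $M_{\lambda,\mu}$. Conversely, these modules are unitary by the coset construction. ∎

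For $\mathfrak g=\mathfrak{sl}_N$, the admissible values are $c=(N-1)\big(1-\frac{N(N+1)}{m(m+1)}\big)$ with $m\ge N$. The case $N=2$ is Theorem 1.1.

## References

- [A1] T. Arakawa, *Rationality of W-algebras: principal nilpotent cases*, Ann. of Math. 182 (2015).
- [A2] T. Arakawa, *Introduction to W-algebras and their representation theory*, in: Perspectives in Lie Theory, Springer, 2017.
- [ACL] T. Arakawa, T. Creutzig, A. Linshaw, *W-algebras as coset vertex algebras*, Invent. Math. 218 (2019).
- [AFO] M. Aganagic, E. Frenkel, A. Okounkov, *Quantum q-Langlands correspondence*, Trans. Moscow Math. Soc. 79 (2018).
- [AKMP] D. Adamović, V. Kac, P. Möseneder Frajria, P. Papi, *Defining relations for minimal unitary quantum affine W-algebras*, Comm. Math. Phys. 405 (2024).
- [BBSS] F. Bais, P. Bouwknegt, M. Surridge, K. Schoutens, *Coset construction for extended Virasoro algebras*, Nuclear Phys. B 304 (1988).
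- [BS] P. Bouwknegt, K. Schoutens, *W symmetry in conformal field theory*, Phys. Rep. 223 (1993).
- [Bu] D. Buchholz, *Harmonic analysis of local operators*, Comm. Math. Phys. 129 (1990).
- [CKLW] S. Carpi, Y. Kawahigashi, R. Longo, M. Weiner, *From vertex operator algebras to conformal nets and back*, Mem. Amer. Math. Soc. 254 (2018).
- [CLWY] S. Collier, Y.-H. Lin, Y. Wang, X. Yin, *Modular bootstrap revisited*, JHEP (2018).
- [CTW] S. Carpi, Y. Tanimoto, M. Weiner, *Local energy bounds and strong locality in chiral CFT*, Comm. Math. Phys. 390 (2022).
- [FH] C. Fewster, S. Hollands, *Quantum energy inequalities in two-dimensional conformal field theory*, Rev. Math. Phys. 17 (2005).
- [FQS] D. Friedan, Z. Qiu, S. Shenker, *Details of the non-unitarity proof for highest weight representations of the Virasoro algebra*, Comm. Math. Phys. 107 (1986).
- [GKO] P. Goddard, A. Kent, D. Olive, *Unitary representations of the Virasoro and super-Virasoro algebras*, Comm. Math. Phys. 103 (1986).
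- [K] V. Kac, *Infinite Dimensional Lie Algebras*, 3rd ed., Cambridge, 1990.
- [KK] V. Kac, D. Kazhdan, *Structure of representations with highest weight of infinite-dimensional Lie algebras*, Adv. Math. 34 (1979).
- [KMP1] V. Kac, P. Möseneder Frajria, P. Papi, *Unitarity of minimal W-algebras and their representations I*, Comm. Math. Phys. 401 (2023).
- [KMP2] V. Kac, P. Möseneder Frajria, P. Papi, *On unitary vertex operator algebras*, arXiv:2610.29878.
- [KR] V. Kac, A. Raina, *Bombay Lectures on Highest Weight Representations of Infinite Dimensional Lie Algebras*, World Scientific, 1987.
- [La] R. Langlands, *On unitary representations of the Virasoro algebra*, in: Infinite-Dimensional Lie Algebras and Their Applications, World Scientific, 1988.
- [Li] H. Li, *Symmetric invariant bilinear forms on vertex operator algebras*, J. Pure Appl. Algebra 96 (1994).
- [Mi] S. Mizoguchi, *Non-unitarity theorem for the A type $W_n$ algebra*, Phys. Lett. B 231 (1989).
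- [Ni] M. Niestijl, *Generalized positive energy representations of groups of jets*, arXiv preprint, November 2022.
- [OAI] OpenAI, *Strongly rational unitary vertex operator algebras and conformal nets*, preprint, September 2026.
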